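\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\hp}{\hat\phi}
\newcommand{\eps}{\epsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\RE}{\operatorname{Re}}

\title{The logarithmic pair of critical percolation:\\ all correlations, null-vector equations and exact constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Camia and Feng introduced an energy field and a logarithmic partner for critical site percolation on the triangular lattice. We show that both are limits of local lattice fields, that all their mixed correlations with the spin field converge, and that they transform as a Jordan cell under conformal maps. We prove the second-order BPZ equation for the energy field in the bulk. We also determine two universal constants: the coefficient $2\sqrt3/\pi$ predicted by Vasseur, Jacobsen and Saleur, and the coefficient $\Gamma(3/4)^2/(3\Gamma(1/4)^2)$ of the logarithm in the four-spin function.
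\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Critical planar percolation is a basic example of a model whose scaling limit should be a logarithmic conformal field theory \cite{Gur93}. On the triangular lattice, Camia \cite{Cam24} proved that the correlations of a spin field $\psi$ have conformally covariant limits. Camia and Feng \cite{CF24} then found a logarithmic singularity in its four-point function.

In \cite{CF25} they constructed an energy field $\phi$ and a logarithmic partner $\hp$. For the partner they obtained $\la\hp\psi\psi\ra$, $\la\hp\phi\ra$ and $\la\hp\hp\ra$ in the plane, in terms of undetermined constants. Their definition of $\hp$ involves a second cutoff, removed after the lattice spacing, and they left its higher correlations open.

The physics literature predicts more. Vasseur, Jacobsen and Saleur \cite{VJS12} obtained the strength of the logarithmic coupling from the $Q\to1$ limit of the Potts model. The energy field should be degenerate at level two, and hence satisfy a BPZ equation \cite{BPZ84,DF84}; see \cite{He24} for its behavior at central charge zero. Recent exact results concern boundary four-point connectivities \cite{Cai26}, two-point functions in the disk \cite{JSW26}, and three-point constants of fields with legs \cite{ACJ26}. To our knowledge, the predictions proved below were open.

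\subsection{New contributions and future directions}

We show that
\begin{itemize}
\item the partner needs no second cutoff, since it is the limit of a function of three consecutive spins;
\item all mixed correlations of $\psi,\phi,\hp$ exist, in the plane and in Jordan domains, and obey the logarithmic covariance rule;
\item every whole-plane correlation containing $\phi$ satisfies the BPZ equation;
\item the logarithmic coupling, the constant $C_L$ of \cite{CF25} and the function $\la\phi\phi\psi\psi\ra$ can be computed exactly.
\end{itemize}

The main tool is a norm on local fields that reduces estimates at many points to estimates in one disk. We combine it with the couplings of Garban, Pete and Schramm \cite{GPS13} and the dyadic decomposition of \cite{CF24}. The coupling constant comes from explicit SLE martingales, with a three-arm boundary condition in the manner of \cite{LSW02}; see \cite{MW26} for other recent uses of that method. The BPZ equation is first verified in quadrilaterals and hexagons, using Coulomb gas integrals \cite{DF84,Dub06}. The eight-arm exponent is large enough that these two cases imply the general one.

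We do not determine the non-logarithmic constant $C_0$ of \cite{CF25}, nor the second-order term of the sequence $\Lambda_a$ below. We treat the fields only through their correlations.

\subsection{Definitions and main results}

Color the sites of the triangular lattice of mesh $a$ black or white, independently and with equal probability. We identify sites with hexagons and round points of the plane to sites. Give independent uniform signs to the black clusters. Let $S_z$ be the sign of the cluster of $z$, with $S_z=0$ if $z$ is white. Write $\la\cdot\ra$ for the whole-plane expectation, $\pi_a$ for the probability of a black path from $0$ to distance $1$, and $\mathcal E_z=S_{z-a}S_{z+a}-\la S_{z-a}S_{z+a}\ra$. Our lattice fields are
\begin{equation}\label{fields}
\psi_a(z)=\pi_a^{-1}S_z,\qquad \phi_a(z)=a^{-5/4}(2S_z^2-1),\qquad
\hp_a(z)=c_*a^{-5/4}\mathcal E_z-\Lambda_a\phi_a(z),
\end{equation}
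where the numbers $c_*$ and $\Lambda_a$ are defined in Section~\ref{sec:conv}. Thus $\phi_a$ is simply the rescaled color of a site. For a conformal map $f$, put
\begin{equation}\label{transf}
\psi^f=|f'|^{5/48}\,\psi\circ f,\qquad \phi^f=|f'|^{5/4}\,\phi\circ f,\qquad
\hp^f=|f'|^{5/4}\big(\hp\circ f-\lambda\log|f'|\;\phi\circ f\big).
\end{equation}

\begin{theorem}\label{T1}
Let $\lambda=\sqrt3/\pi$. There are $c_*>0$ and $\Lambda_a=(\lambda+o(1))\log(1/a)$ with the following properties. Let $\Omega$ be the plane, or a Jordan domain with white exterior, and let $O_1,\dots,O_k\in\{\psi,\phi,\hp\}$.
\begin{enumerate}
\item[(i)] The limit $\la\prod_jO_j(z_j)\ra_\Omega=\lim_{a\to0}\la\prod_jO_{j,a}(z_j)\ra_\Omega$ exists, locally uniformly over distinct points.
\item[(ii)] If $f$ is a conformal map between Jordan domains, or a M\"obius map with $f(z_j)\neq\infty$ in the case of the plane, then $\la\prod_jO_j^f(z_j)\ra_{f(\Omega)}=\la\prod_jO_j(z_j)\ra_\Omega$.
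\item[(iii)] There are constants $c_\psi,\nu_0,c>0$ such that, inside every such correlation, as $u\to0$,
\[
\psi(z-\tfrac u2)\psi(z+\tfrac u2)=c_\psi|u|^{-5/24}+\nu_0|u|^{25/24}\big(\hp(z)-\lambda\log|u|\,\phi(z)\big)+O(|u|^{25/24+c}).
\]
\item[(iv)] The energy field and the partner defined in \cite{CF25} converge inside all these correlations, to $(\lambda/c_*)\phi$ and $\nu_0\hp$ respectively.
\end{enumerate}
\end{theorem}

Define the weight operator by $\mathsf h\psi=\frac5{96}\psi$, $\mathsf h\phi=\frac58\phi$ and $\mathsf h\hp=\frac58\hp-\frac\lambda2\phi$. Let $\mathsf h_j$ be its action on the $j$th field. Derivatives in complex variables are Wirtinger derivatives.

\begin{theorem}\label{T2}
In the plane, for any $O_j\in\{\psi,\phi,\hp\}$ and in the sense of distributions on distinct points,
\[
\Big[\frac23\partial_z^2+\sum_j\Big(\frac{\partial_{z_j}}{z_j-z}-\frac{\mathsf h_j}{(z_j-z)^2}\Big)\Big]\Big\la\phi(z)\prod_jO_j(z_j)\Big\ra=0 .
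\]
\end{theorem}

Rescaling $\hp$ would rescale $\lambda$. The next statements are independent of all normalizations. Write $z_{ij}=z_i-z_j$.

\begin{theorem}\label{T3}
\begin{enumerate}
\item[(i)] Take $a=1$. Let $\mathcal C_z$ be the event that $z-1$ and $z+1$ lie in the same black cluster. Let $P_2(z)$ be the probability that two distinct black clusters each meet both $\{-1,1\}$ and $\{z-1,z+1\}$. Then
\[
\frac{\operatorname{Cov}(\mathbf 1_{\mathcal C_0},\mathbf 1_{\mathcal C_z})}{P_2(z)}\sim\frac{2\sqrt3}{\pi}\log|z|\qquad(|z|\to\infty).
\]
\item[(ii)] As $y=z_{12}z_{34}/(z_{13}z_{24})\to0$,
\[
\frac{\la\psi(z_1)\psi(z_2)\psi(z_3)\psi(z_4)\ra}{\la\psi(z_1)\psi(z_2)\ra\la\psi(z_3)\psi(z_4)\ra}
=1+C_L|y|^{5/4}\log\frac1{|y|}+O(|y|^{5/4}),\qquad C_L=\frac{\Gamma(3/4)^2}{3\,\Gamma(1/4)^2}.
\]
\item[(iii)] Let $x=z_{13}z_{24}/(z_{14}z_{23})$ and $\tau=\frac5{12}\Gamma(1/4)^2/\Gamma(3/4)^2$. For $|x|\le1$,
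\begin{multline*}
\frac{\la\phi(z_1)\phi(z_2)\psi(z_3)\psi(z_4)\ra\,\la\psi(z_3)\psi(z_4)\ra}{\la\phi(z_1)\psi(z_3)\psi(z_4)\ra\,\la\phi(z_2)\psi(z_3)\psi(z_4)\ra}\\
=\frac{\big|{}_2F_1(-\frac12,-\frac54;\frac14;x)\big|^2-\tau^2|x|^{3/2}\big|{}_2F_1(\frac14,-\frac12;\frac74;x)\big|^2}{|1-x|^{5/2}} .
\end{multline*}
\end{enumerate}
\end{theorem}

Part (i) is the site-percolation form of the prediction of \cite{VJS12}. In (iii), exchanging $z_3$ and $z_4$ covers $|x|\ge1$.

\begin{remark}
Theorem~1.4 of \cite{CF25} asserts that the mixed correlations of $\phi$ and $\psi$ are positive. This is not so: the function in (iii) is negative on the unit circle near $x=1$, by \eqref{near1} below. In Step~3 of the proof there for two energy fields, the decomposition of the event that $z_3$ and $z_4$ are connected omits one case. It is the case where the connection can avoid either of two disks but not both, and it contributes with the opposite sign. We use no result of \cite{CF25}.
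\end{remark}

\section{Preliminary results}

We write $\lesssim$ for an inequality up to a constant independent of $a$ and of the radii. The exponent $c>0$ may decrease from line to line. Disks $B_r$ are centered at a site $z$ and have radius at least $10a$.

\subsection{Arm events, couplings and the scaling limit}

A \emph{polygon} $\Omega$ is a finite simply connected union of hexagons, together with a coloring of the adjacent hexagons. The color changes at an even number $n(\Omega)$ of \emph{marked points}, which cut the boundary into arcs. A \emph{quad} is a polygon with $n=4$, and $Q_R$ denotes a disk of radius $R$ with four equally spaced marked points. Polygons \emph{converge} if their Riemann maps converge uniformly on the closed unit disk and the preimages of their marked points converge to distinct points. Jordan domains are discretized so as to converge in this sense.

We use RSW estimates, quasi-multiplicativity and the gluing of separated arms \cite{Nol08}, together with the following known results.

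\medskip\noindent\textbf{(P1) Arm estimates.}
Let $\alpha_k(r,R)$ be the probability of $k$ alternating arms between radii $r$ and $R$ (one black arm if $k=1$). Then $\alpha_4\asymp(r/R)^{5/4}$ \cite{DGLZ}, while $\alpha_6\lesssim(r/R)^2$ and $\alpha_8\lesssim(r/R)^5$ \cite{SW01}. The half-plane three-arm probability is $O((r/R)^2)$. As $a\to0$, the probability of a black path from a site to distance $R$ is asymptotic to $\pi_aR^{-5/48}$ \cite{GPS13}. The probability that the center of $Q_R$ is pivotal for the crossing is asymptotic to a positive constant times $(a/R)^{5/4}$; see \cite{DGLZ} and \cite[Theorem~1.6]{CF24}.

\medskip\noindent\textbf{(P2) Couplings.}
For a quad $Q\supset B_R$, let $\mathcal A_r(Q)$ be the event that the colors outside $B_r$ do not determine whether the black arcs are connected. Equivalently, four alternating arms join $B_r$ to the four arcs. For any quads $Q,Q'\supset B_R$, the laws conditioned on $\mathcal A_r(Q)$ and on $\mathcal A_r(Q')$ can be coupled so that the following holds with probability $1-O((r/R)^c)$. Both configurations contain the colored boundary of a common quad $Q^*$ with $B_r\subset Q^*\subset B_R$, and they agree in $Q^*\setminus B_r$.

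This is the coupling by faces of \cite[Section~3]{GPS13}; see also \cite[Sections~3 and~5]{DGLZ}. The outer quads may be arbitrary. Indeed, exploring the four interfaces inwards produces a conditioned law of the same kind, and the strong separation lemma of \cite{GPS13}, which holds for arbitrary faces, gives a uniformly positive chance of coupling at each dyadic scale.

The same holds for polygons with exactly one black arc (possibly the whole boundary), conditioned on a black path from $B_r$ to that arc, with $Q^*$ bounded by a black circuit. This is the monotone coupling of \cite[Lemma~2.1]{Cam24}.

\medskip\noindent\textbf{(P3) Scaling limit} \cite{Smi01,CN06,CN07,GPS13,GMQ21}.
The interfaces converge in law, in the plane and along convergent polygons. The limit is conformally invariant, as is its restriction to a simply connected subdomain of the sphere. An interface started from a marked point converges to $\mathrm{SLE}_6$. Connections between smooth curves and boundary arcs, and interfaces stopped on smooth curves, are almost surely continuous functionals of the limit. (As usual, rough boundaries are reduced to smooth interior ones by RSW estimates around the endpoint of an extremal crossing.)

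\subsection{A norm on local fields}

A \emph{field supported in} a disk $B$ is a function $O$ of $(S_x)_{x\in B}$. It is \emph{even} or \emph{odd} according to its behavior under $S\mapsto-S$. It is a \emph{color field} if it depends only on $(S_x^2)$.

Let $\Pi$ record the colors of the boundary sites of $B$, and the partition of the black ones by black paths in $B$. Given signs $s$ for the blocks of $\Pi$, let $[O](\Pi,s)$ be the conditional expectation of $O$ given $\Pi$, with independent uniform signs on the remaining clusters. Define
\[
\|O\|_B=\E\max_s|[O](\Pi,s)|,\qquad \|O\|_r=\|O\|_{B_r}.
\]
Let $M_rO$ be the average of $[O](\Pi,s)$ over $s$ for $B=B_r$. This is a color field supported in $B_r$.

The exterior of a disk interacts with its interior only through $(\Pi,s)$, and the variables $\Pi$ of disjoint disks are independent. So for fields $O_j$ supported in disjoint disks $B^j\subset B$,
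\begin{equation}\label{prod}
\Big|\Big\la\prod O_j\Big\ra\Big|\le\Big\|\prod O_j\Big\|_B\le\prod\|O_j\|_{B^j}.
\end{equation}
In particular $\|O\|_r$ decreases in $r$. Flipping the site $z$ changes $\Pi$ only on a four-arm event, so (P1) gives $\|\phi_a\|_r\lesssim r^{-5/4}$.

In a polygon, let $\xi$ be the partition of the black arcs by black paths inside it. Let $s$ assign signs to the blocks of $\xi$, and hence to the clusters touching them. Write $\la O;\xi,s\ra_\Omega$ for the expectation of $O$ times the indicator of $\xi$, and put
\[
|O|_\Omega=\sum_\xi\max_s|\la O;\xi,s\ra_\Omega|,\qquad
\osc_\Omega O=\sum_\xi\big(\max_s-\min_s\big)\la O;\xi,s\ra_\Omega .
\]
The same conditioning shows that $|\prod O_j|_\Omega\le\prod\|O_j\|_{B^j}$ when the disks lie in $\Omega$. If $O$ is supported in $B_\rho\subset\Omega$, it also gives $\osc_\Omega O\le2\|O-M_\rho O\|_\rho$.

\begin{lemma}\label{explore}
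For $R\ge2\rho$ there is an exploration of $B_R$ that leaves a random polygon $\Omega\supset B_\rho$, with marked points on $\partial B_\rho$, such that $\PP(n(\Omega)\ge k)\lesssim\alpha_k(\rho,R)$ for even $k\geq 4$. For $O$ supported in $B_\rho$,
\[
\|O\|_R\le\E|O|_\Omega,\qquad \|O-M_RO\|_R\le\E\osc_\Omega O .
\]
\end{lemma}

\begin{proof}
Reveal the boundary sites of $B_R$. As long as an unrevealed site outside $B_\rho$ forms a lattice triangle with two revealed sites of different colors, reveal it. Let $\Omega$ be the unrevealed component containing $B_\rho$. Every revealed site is joined to $\partial B_R$ by a revealed path of its own color. This gives $n(\Omega)$ alternating arms, and it shows that each black arc takes its sign from a block of $\Pi$.

Given the colors in $B_R\setminus\Omega$, the colors in $\Omega$ are unbiased and $\Pi$ is a function of $\xi$. Hence, for any functions $X(\Pi)$ and $s(\Pi)$,
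\[
\E\big[X(\Pi)\,[O](\Pi,s(\Pi))\big]=\E\sum_\xi X_\xi\,\la O;\xi,s_\xi\ra_\Omega ,
\]
where $X_\xi$ and $s_\xi$ are the corresponding values. For the first bound, let $s$ maximize $|[O]|$ and let $X$ be the sign of that value. For the second, subtract the identities with $X=1$ for a maximizing and a minimizing $s$.
\end{proof}

\subsection{Expansions of local fields}

In a quad, write $\mathrm{cr}$ and $\mathrm{no}$ for the partitions with and without a black crossing. For even $O$ put
\[
K_O(Q)=\la O;\mathrm{cr},++\ra_Q,\qquad D_O(Q)=\tfrac12\big(\la O;\mathrm{no},++\ra_Q-\la O;\mathrm{no},+-\ra_Q\big).
\]
For example, $K_{\phi_a}(Q)=\frac12a^{-5/4}\PP(z\text{ is pivotal})$. Also, $D_{S_xS_y}(Q)$ is the probability that there is no crossing and that $x$ and $y$ are joined to different black arcs.

\begin{lemma}\label{quad}
There are linear functionals $\nu$ on even fields and $\kappa$ on centered color fields such that, for fields $O$ and $g$ supported in $B_r$ and quads $Q\supset B_R$,
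\begin{align*}
|D_O(Q)-\nu(O)K_{\phi_a}(Q)|&\lesssim(r/R)^{5/4+c}\|O\|_r,& |\nu(O)|&\lesssim r^{5/4}\|O\|_r,\\
|K_g(Q)-\kappa(g)K_{\phi_a}(Q)|&\lesssim(r/R)^{5/4+c}\|g\|_r,& |\kappa(g)|&\lesssim r^{5/4}\|g\|_r .
\end{align*}
\end{lemma}

\begin{proof}
Condition on the colors outside $B_r$. Off $\mathcal A_r(Q)$, the contribution to $K_g$ vanishes because $g$ is centered. The contribution to $D_O$ vanishes too: either the crossing is certain, or at most one black arc is joined to $B_r$ and $O$ is even.

On $\mathcal A_r(Q)$ the contributions are bounded by $\|g\|_r$ and $\|O\|_r$. If $Q^*$ is as in (P2), its four arcs are joined to the four arcs of $Q$, so the contributions depend only on the colors in $Q^*\setminus B_r$. By (P2), there are therefore numbers $d(O)$ and $k(g)$, the limits as $Q$ exhausts the plane, with
\begin{align*}
D_O(Q)&=\PP(\mathcal A_r(Q))\big[d(O)+O((r/R)^c\|O\|_r)\big],\\
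K_g(Q)&=\PP(\mathcal A_r(Q))\big[k(g)+O((r/R)^c\|g\|_r)\big].
\end{align*}
Taking $Q=Q_R$ shows that $k(\phi_a)\asymp r^{-5/4}$. Set $\nu=d/k(\phi_a)$ and $\kappa=k/k(\phi_a)$, and use $\PP(\mathcal A_r(Q))\lesssim(r/R)^{5/4}$. Being limits of $D_O/K_{\phi_a}$ and $K_g/K_{\phi_a}$, these functionals do not depend on $r$.
\end{proof}

\begin{proposition}\label{even}
If $O$ is even, is supported in $B_r$ and has $\nu(O)=0$, there is a number $\kappa(O)$ with $|\kappa(O)|\lesssim r^{5/4}\|O\|_r$ and
\[
\|O-\la O\ra-\kappa(O)\phi_a\|_R\lesssim(r/R)^{5/4+c}\|O\|_r\qquad(R\ge r).
\]
\end{proposition}

\begin{proof}
Let $g$ be a centered color field supported in $B_r$. If $n(\Omega)\le2$, then $|g|_\Omega=\osc_\Omega O=0$. If $n(\Omega)=4$, then $|g|_\Omega=2|K_g(\Omega)|$ and $\osc_\Omega O=2|D_O(\Omega)|$. Lemma~\ref{explore} with inner radius $r$ therefore gives
\[
\|g\|_\rho\lesssim(r/\rho)^{5/4}\|g\|_r,\qquad \|O-M_\rho O\|_\rho\lesssim(r/\rho)^{5/4}\|O\|_r .
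\]
Now suppose that $\kappa(g)=0$, and apply Lemma~\ref{explore} with $\rho=\sqrt{rR}$. Use Lemma~\ref{quad} when $n=4$, and the last display when $n\ge6$. This gives
\[
\|g\|_R\lesssim\big[(\rho/R)^{5/4}(r/\rho)^{5/4+c}+(\rho/R)^2(r/\rho)^{5/4}\big]\|g\|_r .
\]
Subtracting $\kappa(g)\phi_a$ from a general $g$, we obtain the proposition for color fields. The same argument, with $\nu(O)=0$, gives
\begin{equation}\label{oscgain}
\|O-M_RO\|_R\lesssim(r/R)^{5/4+c}\|O\|_r .
\end{equation}

Put $r_j=2^jr$, $g_0=M_rO$ and $g_j=M_{r_j}O-M_{r_{j-1}}O$. By \eqref{oscgain}, $\|g_j\|_{r_j}\lesssim2^{-j(5/4+c)}\|O\|_r$. So the series $\kappa(O)=\sum_j\kappa(g_j-\la g_j\ra)$ converges, with terms $O(2^{-cj}r^{5/4}\|O\|_r)$. If $r_J\le R<r_{J+1}$, write $O=\sum_{j\le J}g_j+(O-M_{r_J}O)$. Apply the color case to each $g_j$ and \eqref{oscgain} to the remainder. These terms and the tail of the series contribute $O((J+1)(r/R)^{5/4+c}\|O\|_r)$ in total. Decreasing $c$ absorbs the factor $J+1$.
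\end{proof}

It follows that
\begin{equation}\label{ratios}
\nu(O)=\lim_{R\to\infty}\frac{D_O(Q_R)}{K_{\phi_a}(Q_R)},\qquad
\kappa(O)=\lim_{R\to\infty}\frac{K_{O-\la O\ra}(Q_R)}{K_{\phi_a}(Q_R)}\quad\text{if }\nu(O)=0,
\end{equation}
with errors $O(r^{5/4}(r/R)^c\|O\|_r)$ uniformly in $a$. The center and orientation of $Q_R$ are immaterial. Moving the base site from $z$ to $z'$ multiplies both functionals by $\lim K_{\phi_a(z)}/K_{\phi_a(z')}$. This limit is $1$, since $Q_R$ can be taken symmetric under the point reflection that exchanges $z$ and $z'$. Hence $\nu$ and $\kappa$ are linear, and invariant under lattice translations and point reflections.

\begin{proposition}\label{odd}
For odd $O$ supported in $B_r$, there is a number $\mu(O)$ such that
\[
\|O-\mu(O)\psi_a(z)\|_R\lesssim\alpha_1(r,R)(r/R)^c\|O\|_r\qquad(R\geq r).
\]
\end{proposition}

\begin{proof}
Let $\Omega\supset B_\rho$ have exactly one black arc, with sign $+$. By oddness and the one-arm coupling in (P2),
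\[
\la O\ra_\Omega=\PP_\Omega(B_r\text{ is joined to the arc})\,\big[m(O)+O((r/\rho)^c\|O\|_r)\big]
\]
for a number $m(O)$. Quasi-multiplicativity gives $m(\psi_a)\asymp\|\psi_a\|_r$. Set $\mu=m/m(\psi_a)$. After subtracting $\mu(O)\psi_a$, we may assume that $m(O)=0$.

Apply Lemma~\ref{explore} with $\rho=\sqrt{rR}$. Polygons with $n\le2$ contribute $O(\alpha_1(r,R)(r/\rho)^c\|O\|_r)$, because their black arc is joined to $\partial B_R$. By oddness, $\|O\|_\rho\lesssim\alpha_1(r,\rho)\|O\|_r$. So the other polygons contribute $O((\rho/R)^{5/4}\alpha_1(r,\rho)\|O\|_r)$, which is also small enough.
\end{proof}

\section{Correlations of the energy field and its partner}

In Section~\ref{sec:conv} we prove Theorem~\ref{T1}(i)--(iii) for an unidentified $\lambda\in\mathbb R$, with $\lambda\phi$ in place of $\phi$. In Section~\ref{sec:lambda} we show that $\lambda=\sqrt3/\pi$, which removes this restriction.

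\subsection{Convergence and conformal covariance}\label{sec:conv}

For a smooth annulus $A$, let $S_A$ be the spin of a black circuit in $A$ that surrounds the hole and is joined to it. Put $S_A=0$ if there is none. All such circuits lie in one cluster. A \emph{macroscopic field} $P$ is a polynomial in such variables, with coefficients independent of $a$. Write $P^f$ for the result of replacing each $A$ by $f(A)$. By (P3), correlations of macroscopic fields converge and are conformally invariant.

Call $O$ \emph{approximable} if the following holds. Given $z$, numbers $R,\eps>0$, and finitely many maps $f$ that are conformal near $z$, there is a macroscopic $P$ supported in $B_\eps(z)$ such that, for each $f$,
\[
\limsup_{a\to0}\|O_a^f(z)-P^f\|_{B_R(f(z))}\le\eps .
\]
Here $O_a^f$ is given by \eqref{transf}, with $f(z)$ replaced by any sites converging to it. By \eqref{prod}, correlations of approximable fields of bounded norm converge locally uniformly and satisfy Theorem~\ref{T1}(ii). This also holds along convergent polygons, for each $(\xi,s)$. The limits are continuous in the insertion points and in the marked points.

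\medskip\noindent\textbf{Step 1: the spin field.}
By Proposition~\ref{odd}, $\mu(S_A)$ is approximated, uniformly in small $a$, by the ratio $\la S_A\ra/\la\psi_a\ra$ in a large disk with black boundary. By (P1) and (P3) it therefore has a limit $\bar\mu(A)$. This limit is positive by RSW, continuous in $A$, and homogeneous of degree $5/48$ under similarities.

For $A_r=B_r\setminus B_{r/2}$, it follows that $\bar\mu(f(A_r))\sim|f'(z)|^{5/48}\bar\mu(A_r)$ as $r\to0$. The error in Proposition~\ref{odd} is $O(r^{5/48+c})$ as $a\to0$. So the fields $S_{A_r}/\bar\mu(A_r)$ show that $\psi$ is approximable. This recovers the spin correlations of \cite{Cam24}, including $\la\psi(x)\psi(y)\ra=c_\psi|x-y|^{-5/24}$.

\medskip\noindent\textbf{Step 2: construction of the partner.}
Let $x,y$ be sites at distance $\ell\ge2a$. Gluing of arms gives $\nu(S_xS_y)\gtrsim\alpha_1(a,\ell)^2\ell^{5/4}$, while \eqref{prod} gives $\|S_xS_y\|\lesssim\alpha_1(a,\ell)^2$ in any disk containing $B_{\ell/3}(x)\cup B_{\ell/3}(y)$. Hence
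\[
W^{x,y}=\frac{S_xS_y-\la S_xS_y\ra}{\nu(S_xS_y)}
\]
has $\nu(W^{x,y})=1$ and norm $O(\ell^{-5/4})$. Put $k_a(y-x)=\kappa(W^{x,y}-W^{0,1})$. This depends only on $y-x$, because a point reflection exchanges $W^{x,y}$ with any given translate of it.

By scaling, $\nu(\mathcal E_z)=a^{5/4}/c_*$ for a constant $c_*>0$. Set $\Lambda_a=k_a(2a)$. Then \eqref{fields} reads $\hp_a=W^{z-a,z+a}-\Lambda_a\phi_a$.

Apply Proposition~\ref{even} to the successive differences of the fields $W^{z-2^ja,z+2^ja}$, and sum the geometric series of errors. For $x,y\in B_\delta$ with $|x-y|\ge\max(\delta/10,2a)$ and $R\ge2\delta$, we obtain
\begin{equation}\label{ope}
\|W^{x,y}-\hp_a(z)-k_a(y-x)\phi_a(z)\|_R\lesssim R^{-5/4}(\delta/R)^c,\qquad |k_a(u)|\lesssim1+\big|\log|u|\big| .
\end{equation}
In particular, $\|\hp_a\|_r\lesssim r^{-5/4}(1+|\log r|)$. Given any even $O$ supported in $B_r$, we may subtract $\nu(O)W^{x,y}$ with $|x-y|\asymp r$ and apply Proposition~\ref{even}. For fixed $R$ this gives
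\begin{equation}\label{vac}
\|O-\la O\ra\|_R\lesssim r^{5/4}(1+|\log r|)\|O\|_r .
\end{equation}

\medskip\noindent\textbf{Step 3: the coefficients.}
Fix $x\neq y$. By Step~1 and (P1), the ratios in \eqref{ratios} converge as $a\to0$ for $\psi_a(x)\psi_a(y)$, and then for $W^{x,y}-W^{0,1}$. Since the errors in \eqref{ratios} are uniform in $a$, both $\nu(\psi_a(x)\psi_a(y))$ and $k_a(y-x)$ converge.

By covariance under similarities, the first limit is $\nu_0|x-y|^{25/24}$ with $\nu_0>0$. The second limit satisfies $k(uv)=k(u)+k(v)$ on $\mathbb C^*$ and is locally bounded. Therefore $k(u)=-\lambda\log|u|$ for some $\lambda\in\mathbb R$.

By lattice scaling, $k_a(2^ja)-k_a(2^{j+1}a)=k_{2^{-j}}(1)-k_{2^{-j}}(2)$, which tends to $\lambda\log2$ as $j\to\infty$. Summing over $j$ gives $\Lambda_a=(\lambda+o(1))\log(1/a)$.

\medskip\noindent\textbf{Step 4: approximation of the pair.}
Let
\[
Y^{x,y}=\frac{\psi_a(x)\psi_a(y)-c_\psi|x-y|^{-5/24}}{\nu_0|x-y|^{25/24}} .
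\]
For fixed $R$ and $x,y$ as in \eqref{ope}, Steps 2 and 3 give
\begin{equation}\label{opelim}
\limsup_{a\to0}\big\|Y^{x,y}-\hp_a(z)+\lambda\log|x-y|\,\phi_a(z)\big\|_R\lesssim\delta^c .
\end{equation}
Take $x,y=z\mp u/2$, and transform the two spin fields by $f$. Since $f'(x)f'(y)u^2/(f(y)-f(x))^2=1+O(u^2)$, the result is
\[
|f'(z)|^{5/4}(1+O(|u|))\,Y^{f(x),f(y)}+O(|u|^{3/4}).
\]
By \eqref{opelim}, this equals $\hp_a^f(z)-\lambda\log|u|\,\phi_a^f(z)$ up to $O(|u|^c)$ in norm. Linear combinations of the cases $u$ and $2u$ isolate $\hp_a^f$ and $\lambda\phi_a^f$, up to $O(|u|^c|\log|u||)$. The coefficients do not depend on $f$. By Step~1, $\hp$ and $\lambda\phi$ are therefore approximable. This proves (i) and (ii), and \eqref{opelim} gives (iii).

\subsection{Polygons and the value of $\lambda$}\label{sec:lambda}

Insert a field at the center of the unit disk, with marked points $e^{i\theta_j}$, where $\theta_1<\dots<\theta_n<\theta_1+2\pi$. Write $\theta_{jk}=\theta_j-\theta_k$ and
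\[
\LL_j=3\partial_j^2+\sum_{k\ne j}\cot\frac{\theta_{kj}}2\,\partial_k+\frac54,\qquad
G_n=\prod_{j<k}\Big(\sin\frac{\theta_{kj}}2\Big)^{1/3}.
\]
The limits $\la\lambda\phi;\xi\ra$ and $\la\hp;\xi,s\ra$ are bounded, continuous and rotation-invariant functions of $\theta$. They satisfy
\begin{equation}\label{pde}
\LL_j\la\lambda\phi;\xi\ra=0,\qquad \LL_j\la\hp;\xi,s\ra=\la\lambda\phi;\xi\ra .
\end{equation}
To see this, explore the interface from $e^{i\theta_j}$ while it stays near that point. The lattice expectations in the slit polygon are bounded martingales. They pass to the limit by (P3) and Section~\ref{sec:conv}. By locality the curve is a radial $\mathrm{SLE}_6$, for which $d\theta_j=\sqrt6\,dB_t$ and $d\theta_k=\cot(\theta_{kj}/2)\,dt$. By \eqref{transf}, the martingales are $e^{5t/4}\la\lambda\phi;\xi\ra(\theta(t))$ and $e^{5t/4}\la\hp-\lambda t\phi;\xi,s\ra(\theta(t))$. This gives \eqref{pde} in the sense of distributions.

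Direct differentiation shows that
\begin{equation}\label{ground}
\sum_j\LL_j=3G_n^{-2}\operatorname{div}(G_n^2\nabla)+\frac{5n}4,\qquad \LL_jG_n=\frac{16-n^2}{12}G_n .
\end{equation}
The sum is elliptic, so all these functions are smooth. An \emph{open face} is a part of the boundary of the configuration space where exactly one arc has length zero.

\begin{lemma}\label{unique}
Let $F$ be smooth, bounded and rotation invariant, and suppose that it tends to $0$ at every point of every open face. If $n=4$ and $\sum_j\LL_jF=tG_4$ for a constant $t$, then $t=0$ and $F$ is a multiple of $G_4$. If $n=6$ and $\sum_j\LL_jF=0$, then $F=0$.
\end{lemma}

\begin{proof}
Write $G=G_n$. We may assume that $t\ge0$, and we put $t=0$ when $n=6$. Let $\chi$ be a cutoff that vanishes within distance $\delta$ of the faces of codimension two and equals $1$ beyond distance $2\delta$. Then $\int G^2|\nabla\chi|^2\to0$ as $\delta\to0$. Put $v=(F-\eps)_+$, so that $\chi v$ has compact support modulo rotations. Testing the equation against $G^2\chi^2v$ and using \eqref{ground} gives
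\[
3\int G^4\Big|\nabla\frac{\chi v}G\Big|^2+\frac{n(n^2-16)}{12}\int G^2\chi^2v^2+t\int G^3\chi^2v
=\frac{5n\eps}4\int G^2\chi^2v+3\int G^2v^2|\nabla\chi|^2 .
\]
Let $\delta\to0$ and then $\eps\to0$. For $n=6$ we get $F_+=0$, and likewise $F_-=0$. For $n=4$, first add a multiple of $G$ so that $F$ is positive somewhere. Then $t=0$ and $F_+/G$ is a positive constant.
\end{proof}

\begin{proposition}\label{value}
We have $\lambda=\sqrt3/\pi$.
\end{proposition}

\begin{proof}
Take $n=4$ and $G=G_4$, with black arcs $(\theta_1,\theta_2)$ and $(\theta_3,\theta_4)$. Put
\[
J=K_{\hp},\qquad H_+=J+\la\hp;\mathrm{no},++\ra,\qquad H_-=H_+-D_{\hp}.
\]
Thus $H_+$ is the expectation of $\hp$ when the two black arcs are wired together, and $H_-$ is its expectation when they are wired separately.

Since $\nu(\hp_a)=1$, Lemma~\ref{quad} gives $D_{\hp_a}-K_{\phi_a}\to0$. So $K=\lim K_{\phi_a}$ exists and equals $H_+-H_-$. By \eqref{pde}, $\LL_jH_\pm=0$ and $\LL_jJ=\lambda K$. By RSW, $K$ vanishes on the open faces. Hence Lemma~\ref{unique} and (P1) give $K=c_GG$ with $c_G>0$. (This is the four-arm Green's function of \cite{Zha20}; see also \cite{CF24}.)

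\medskip\noindent\emph{Boundary values.}
A change of boundary conditions changes an expectation of $\hp_a(0)$ by at most $2\|\hp_a\|_{1/2}$ times the probability that it affects the connections outside $B_{1/2}$.

Let $v(\theta)$ be the expectation of $\hp$ with a single black arc, of length $\theta$. Wiring a short arc matters only if it is touched by two distinct macroscopic black clusters. This is a half-plane three-arm event, so $v(\theta)=v(0)+O(\theta^2)$. The equation $3v''+\cot(\theta/2)v'+\frac54v=0$ has exponents $0$ and $1/3$ at the origin. Therefore $v=-v_0\cos(\theta/2)$ for some $v_0\in\mathbb R$.

Let $\alpha=(\theta_{21}+\theta_{43})/2$. By RSW, $H_\pm\to-v_0\cos\alpha$ on every open face. The function $J$ has the same limit when a white arc shrinks, and tends to $0$ when a black arc shrinks.

The three-arm bound also gives $H_-=-v_0\cos\alpha+O(\eps)$ when a black arc has length $\eps$. Likewise $H_+=-v_0\cos\alpha+O(\eps)$ when a white arc has length $\eps$. Indeed, turning that arc black matters only if a macroscopic black cluster touches it without touching either neighboring arc.

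\medskip\noindent\emph{Explicit solutions.}
Put
\[
U=\sin\tfrac{\theta_{31}}2\sin\tfrac{\theta_{42}}2,\qquad m=U^{-1}\sin\tfrac{\theta_{21}}2\sin\tfrac{\theta_{43}}2,\qquad w=m(1-m),
\]
so that $G=Uw^{1/3}$. Let $\beta_1=\int_0^1w^{-2/3}dm$ and $\beta_2=\int_0^1w^{-1/3}dm$, so that $\beta_1\beta_2=2\sqrt3\,\pi$. Let $Z(m)=\beta_1^{-1}\int_0^mw^{-2/3}$ be Cardy's function. We claim that
\[
H^*=\cos\alpha+\frac23G\int_0^mw^{-1/3},\qquad
J^*=Z\cos\alpha+G\Big(\frac23\int_0^mZw^{-1/3}+\frac2{\beta_1}\log U\Big)
\]
satisfy
\begin{equation}\label{explicit}
\LL_jH^*=0,\qquad \LL_jJ^*=-\frac4{\beta_1}G .
\end{equation}
The symmetries of the quad that preserve its colors act transitively on the marked points, so it suffices to take $j=1$. Put $c_k=\cot(\theta_{k1}/2)$, $d=c_2-c_4$, $e=c_2+c_4$ and $p=m-\frac12$. Then $c_3=\frac e2+pd$ and
\[
\partial_1m=-\tfrac12wd,\qquad 6\,\partial_1\log G=-\tfrac32e-pd,\qquad
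e^{i\alpha}=\tfrac Ud(c_2+i)(c_3-i)(c_4+i).
\]
Using these identities and Cardy's equation $(\LL_1-\frac54)Z=0$, we find, for any function $k(m)$,
\begin{align*}
G^{-1}\LL_1\cos\alpha&=-\tfrac12w^{2/3}ed,\\
G^{-1}\LL_1(Z\cos\alpha)&=-\tfrac12Zw^{2/3}ed-\tfrac3{2\beta_1}\big(1+\tfrac14e^2+ped+\tfrac14d^2\big),\\
G^{-1}\LL_1(Gk)&=\tfrac34w^{5/3}(w^{1/3}k')'d^2+\tfrac34wk'ed,\\
G^{-1}\LL_1(G\log G)&=\tfrac1{12}\big(\tfrac32e+pd\big)^2-\tfrac54 .
\end{align*}
The choice $k'=\frac23w^{-1/3}$ gives the first half of \eqref{explicit}. For the second half, write $J^*=Z\cos\alpha+Gk+\frac2{\beta_1}G\log G$ with $k'=\frac23Zw^{-1/3}+\frac{4p}{3\beta_1w}$. The third line then equals
\[
\tfrac1{\beta_1}\big(\tfrac38-\tfrac16p^2\big)d^2+\big(\tfrac12Zw^{2/3}+\tfrac p{\beta_1}\big)ed .
\]
In the sum, the coefficients of $e^2$, $ed$ and $d^2$ cancel. The constant term is $-\frac3{2\beta_1}-\frac5{2\beta_1}=-\frac4{\beta_1}$, as claimed.

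\medskip\noindent\emph{Identification.}
Both $H^*$ and $J^*$ are bounded. By Lemma~\ref{unique}, $H_-+v_0H^*$ is a multiple of $G$. When a black arc has length $\eps$, this function is $O(\eps)$, whereas $G\asymp\eps^{1/3}$. So $H_-=-v_0H^*$. The same argument at a white arc gives $H_+=-v_0(H^*-\frac23\beta_2G)$. Therefore $c_G=\frac23v_0\beta_2$.

Finally, $J+v_0J^*$ vanishes on the open faces, and $\LL_j(J+v_0J^*)=(\lambda c_G-4v_0/\beta_1)G$. By Lemma~\ref{unique}, the right side is zero. Thus $\lambda=6/(\beta_1\beta_2)=\sqrt3/\pi$.
\end{proof}

\subsection{Structure constants and the logarithmic observable}

By independence, $\la\phi_a\phi_a\ra=0$ at distinct sites. M\"obius covariance then gives constants $N$ and $b$ such that
\[
\la\phi(z_1)\hp(z_2)\ra=N|z_{12}|^{-5/2},\qquad
\la\phi(z_1)\psi(z_2)\psi(z_3)\ra=c_\psi b\,|z_{12}|^{-5/4}|z_{13}|^{-5/4}|z_{23}|^{25/24}.
\]
The second function is a rescaled pivotal probability, so $b>0$ by gluing of arms. Applying Theorem~\ref{T1}(iii) to it gives $c_\psi b=\nu_0N$, so $N>0$. Applying Theorem~\ref{T1}(iii) to four spins gives the expansion in Theorem~\ref{T3}(ii), with
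\begin{equation}\label{CL}
C_L=\lambda\nu_0b/c_\psi=\lambda b^2/N .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1}(iv)]
The energy field of \cite{CF25} is
\[
\frac{\mathcal E_z}{a^{5/4}|\log a|}=\frac{\hp_a+\Lambda_a\phi_a}{c_*|\log a|},
\]
which differs from $(\lambda/c_*)\phi_a$ by $o(1)$ in norm. In the notation of \cite{CF25}, we thus have $C_1=c_\psi^2$ and $C_2=\lambda c_\psi b/c_*$. Hence $C_1C_L/C_2=c_*\nu_0$. The partner defined there is therefore
\[
\nu_0\big(Y^{z-\delta,z+\delta}+\lambda\log(2\delta)\phi_a\big)+o(1)\qquad(a\to0),
\]
again in norm. Now use \eqref{opelim} and \eqref{prod}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(i)]
Rescale so that the pairs are $z_j\pm a$ with $|z_{12}|=1$, and write $\nu=a^{5/4}/c_*$. Averaging over the signs gives $\la\mathcal E_{z_1}\mathcal E_{z_2}\ra=\operatorname{Cov}+P_2$. Since $\mathcal E=\nu(\hp_a+\Lambda_a\phi_a)$, Theorem~\ref{T1} gives
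\[
\la\mathcal E_{z_1}\mathcal E_{z_2}\ra\sim2\Lambda_a\nu^2N,\qquad \la\phi_a(z_1)\mathcal E_{z_2}\ra\sim\nu N .
\]
It therefore suffices to show that $P_2=\nu\la\phi_a(z_1)\mathcal E_{z_2}\ra+O(a^{5/2+c})$.

Condition on the colors outside $B=B_{1/2}(z_1)$. Both terms vanish unless $z_2\pm a$ are joined to $B$ by distinct clusters of its complement. This event has probability $O(a^{5/4})$. Apply the exploration of Lemma~\ref{explore} in $B$ with $\rho=\sqrt a$, and condition on the colors outside $\Omega$.

If $n(\Omega)\le4$, then either both terms vanish, or $\Omega$ is a quad and they equal $D_{\mathcal E}(\Omega)$ and $\nu K_{\phi_a}(\Omega)$. By Lemma~\ref{quad}, this case contributes $O(\rho^{5/4}(a/\rho)^{5/4+c})$ to the difference. If $n(\Omega)\ge6$, each term requires four arms from $z_1$ to distance $\rho$. This case contributes $O(\rho^2(a/\rho)^{5/4})$. Both bounds are $O(a^{5/4+c})$, as required.
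\end{proof}

\section{The BPZ equation and four-point functions}

\subsection{The energy field in quads and hexagons}

For $n=6$ and $i\in\mathbb Z/6\mathbb Z$, put
\[
I_i=G_6\int_{\theta_i}^{\theta_{i+1}}\prod_{j=1}^6\Big|\sin\frac{u-\theta_j}2\Big|^{-2/3}du .
\]

\begin{lemma}\label{hex}
The function $\la\phi(0);\xi\ra$ vanishes for $n\le2$. It is a multiple of $G_4$ for $n=4$, and a linear combination of the $I_i$ for $n=6$. The $I_i$ are bounded. In the upper half-plane with marked points $x_j$, each function $\Phi=\la\phi(\zeta);\xi\ra$ with $n\le6$ satisfies
\begin{equation}\label{bpzH}
\Big[\frac23\partial_\zeta^2+\sum_j\frac{\partial_{x_j}}{x_j-\zeta}+\frac{\partial_{\bar\zeta}}{\bar\zeta-\zeta}-\frac{5/8}{(\bar\zeta-\zeta)^2}\Big]\Phi=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Xi=\prod_{i<j}(w_i-w_j)^{q_iq_j/12}$ and $h(q)=q(q-2)/24$. For $q_0\in\{2,-3\}$, differentiation gives the Coulomb gas identity
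\begin{equation}\label{coulomb}
\Big[\frac6{q_0^2}\partial_0^2+\sum_{j\ne0}\Big(\frac{\partial_j}{w_j-w_0}-\frac{h(q_j)}{(w_j-w_0)^2}\Big)\Big]\Xi=0 .
\end{equation}
Transported to the half-plane with weight $5/4$, the function $G_4$ becomes a multiple of $\Xi$, with charges $2$ at the $x_j$ and $-3$ at $\zeta$ and $\bar\zeta$. The function $I_i$ becomes a multiple of $\int\Xi\,du$, with one further charge $-4$ at $u$.

Since $h(-4)=1$, the term of \eqref{coulomb} involving $u$ is a total derivative. It integrates to zero, because the integral is a multiple of one over a closed Pochhammer contour. Taking $w_0=\zeta$ shows that $G_4$ and the $I_i$ satisfy \eqref{bpzH}. Taking $w_0=x_j$ gives the chordal $\mathrm{SLE}_6$ martingale equation, whose radial form is $\LL_jI_i=0$.

To bound $I_i$, fix $u$ and order the six points by their distances $d_1\le\dots\le d_6$ from $u$ on the circle. For $j<k$, the $j$th and $k$th points are at distance at most $2d_k$. So the integrand, including the factor $G_6$, is $O(\ell^{1/3}(d_1d_2)^{-2/3})$, where $\ell$ is the distance between the two nearest points. For each pair of points, this expression has a bounded integral.

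When the arc $(\theta_k,\theta_{k+1})$ shrinks, rescale $u$ around it. Each of the three integrals of $|u(u-1)|^{-2/3}$, over $(-\infty,0)$, $(0,1)$ and $(1,\infty)$, equals $\beta_1$. So $I_i\to2\beta_1G_4$ if $k\in\{i-1,i,i+1\}$, and $I_i\to0$ otherwise. Here $G_4$ is evaluated at the other four points. These vectors of boundary coefficients span the four-dimensional space
\[
\{g\in\mathbb R^{\mathbb Z/6\mathbb Z}:\ g_k+g_{k+3}\text{ does not depend on }k\}.
\]

Now let $X$ be a function of $\xi$. By RSW, $\sum_\xi X(\xi)\la\phi;\xi\ra$ tends to $g_kc_GG_4$ when the $k$th arc shrinks, for a coefficient $g_k$. For a black arc $k$, let $\xi_k$ be the partition that isolates $k$ and joins the other two black arcs. Then
\[
g_k=X(\xi_k)-X(\text{all separate}),\qquad g_{k+3}=X(\text{all joined})-X(\xi_k).
\]
So $g$ lies in the space above. A linear combination of the $I_i$ therefore has the same boundary values, and Lemma~\ref{unique} identifies the two functions. The case $n=4$ was treated in Proposition~\ref{value}, and the case $n\le2$ is immediate.
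\end{proof}

\subsection{Proof of the BPZ equation}

Translate so that $z=0$, and let $f_\eps(w)=w+\eps/w$. Suppose that $\Omega\supset B_\eta$ is a limiting polygon with $n\in\{4,6\}$ and with marked points on $\partial B_\eta$. For $|\eps|\ll\eta^2$, let $\Omega^\eps$ be the polygon bounded by $f_\eps(\partial\Omega)$; this is a Schiffer variation of $\Omega$. Write $\Phi(\Omega,w)=\la\phi(w);\xi\ra_\Omega$, and for $h\in\mathbb C$ put
\[
\Delta_h=\frac13\sum_{k=0}^3(-1)^k\Phi(\Omega,i^kh)+\Phi(\Omega^{h^2},0)-\Phi(\Omega,0).
\]

\begin{lemma}\label{fd}
If $|h|/\eta$ is small, then $|16\Delta_h-\Delta_{2h}|\lesssim\eta^{-5/4}(|h|/\eta)^6$, uniformly in $\Omega$.
\end{lemma}

\begin{proof}
By scaling, take $\eta=1$. We first show that $t\mapsto\Delta_{th}$, for real $t$, extends to a holomorphic function on $\{|th|<c\}$ that is bounded uniformly in $\Omega$.

Let $g$ map $\Omega$ onto the unit disk with $g(0)=0$. By Koebe's theorem these maps form a compact family on $B_1$. Extend $f_\eps$ to $B_{1/2}$ by $w+4\eps\bar w$. A uniformizing map $g_\eps$ of $\Omega^\eps$ satisfies $g_\eps\circ f_\eps=V\circ g$, where $V$ is quasiconformal and symmetric in the unit circle. Its Beltrami coefficient is supported in $g(B_{1/2})\subset B_{1/2}$ and in the mirror image of that set. It is linear in $\eps$ on the first set and in $\bar\eps$ on the second.

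By the Ahlfors--Bers theorem \cite{AB60}, the normalized map $V$ is holomorphic in $\eps$ and $\bar\eps$, regarded as independent variables. It is uniformly close to the identity, and it is conformal near the unit circle. Cauchy's formula on $|w|=3/4$ gives the same holomorphic dependence for $g_\eps(0)$ and $g_\eps'(0)$. Now change variables by $V$ in the formulas of Lemma~\ref{hex}. Each factor is multiplied by a holomorphic function of the parameters that is uniformly close to $1$. The same is true when the insertion point moves. Since $G_4$ and the $I_i$ are bounded, the extension exists and is bounded.

The function $\Delta_{th}$ is even in $t$ and vanishes at $0$. It remains to show that its quadratic term vanishes, since $16\Delta_h-\Delta_{2h}$ has no quartic term.

For this, let $g$ map $\Omega$ onto the half-plane instead. Put $\zeta=g(0)$, and evaluate derivatives of $g$ at $0$. To first order, $g_\eps-g+\eps g'(w)/w=(V-\mathrm{id})\circ g$, and $g_\eps$ has no pole at $0$. Up to an infinitesimal M\"obius map, it follows that
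\[
V(v)-v=\frac{\eps g'^2}{v-\zeta}+\frac{\overline{\eps g'^2}}{v-\bar\zeta}+O(|\eps|^2).
\]
Expanding at $w=0$, as in the computation of \cite{LSW03}, gives
\begin{gather*}
\partial_\eps x_j=\frac{g'^2}{x_j-\zeta},\qquad \partial_\eps g_\eps(0)=-\frac32g'',\qquad \partial_\eps\overline{g_\eps(0)}=\frac{g'^2}{\bar\zeta-\zeta},\\
\partial_\eps\log g_\eps'(0)=\frac{g''^2}{4g'^2}-\frac{2g'''}{3g'},\qquad \partial_\eps\log\overline{g_\eps'(0)}=-\frac{g'^2}{(\bar\zeta-\zeta)^2}.
\end{gather*}
On the other hand, $\Phi(\Omega,w)=|g'(w)|^{5/4}\Phi(g(w))$, where $\Phi$ is the half-plane function. Therefore
\[
\frac23\partial_w^2\Phi(\Omega,0)=|g'|^{5/4}\Big[\frac23g'^2\partial_\zeta^2+\frac32g''\partial_\zeta+\frac58\Big(\frac{2g'''}{3g'}-\frac{g''^2}{4g'^2}\Big)\Big]\Phi .
\]
The quadratic term of $\Delta_h$ is $2\RE\big[h^2\big(\frac23\partial_w^2\Phi(\Omega,0)+\partial_\eps\Phi(\Omega^\eps,0)\big)\big]$. The terms containing $g''$ and $g'''$ cancel. What remains in the parentheses is $|g'|^{5/4}g'^2$ times the left side of \eqref{bpzH}, which is zero.
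\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Choose $R$ so that the disks of radius $2R$ about $0$ and the $z_j$ are disjoint. Let $X=\prod_jP_j$, where $P_j$ is a macroscopic field supported near $z_j$. Define
\[
\Delta_hX=\frac13\sum_{k=0}^3(-1)^k\la\phi(i^kh)X\ra+\la\phi(0)X^{f_{h^2}}\ra-\la\phi(0)X\ra .
\]
Put $\eta=|h|^{3/5}$, and apply the exploration of Lemma~\ref{explore} from $\partial B_R$ to $B_\eta$. For $|w|\le2|h|$,
\[
\la\phi_a(w)X\ra=\E\sum_\xi X_\xi\la\phi_a(w);\xi\ra_\Omega .
\]
Here $X_\xi$ is the conditional expectation of $X$ given $\xi$ and the colors in $B_R\setminus\Omega$. It is bounded by the product of the norms of the $P_j$. For $X^{f_\eps}$, use the same formula with the exploration from $f_\eps(\partial B_R)$ to $f_\eps(\partial B_\eta)$.

Polygons with $n\le2$ contribute nothing. Those with $n\ge8$ contribute $O(\eta^5\eta^{-5/4})$, uniformly in $a$.

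For $n\in\{4,6\}$, let $a\to0$. The polygon, and the connections outside it among its black arcs and the annuli of $X$, are determined by the interfaces in $\{|w|>\eta/2\}$. The map $f_\eps$ is conformal there. By (P3), these data converge in law, and their limit for $X^{f_\eps}$ is the image under $f_\eps$ of their limit for $X$. So in the limit the two formulas have the same weights $X_\xi$, with $\Omega$ replaced by $\Omega^\eps$. These polygons have total probability $O(\eta^{5/4})$, and Lemma~\ref{fd} applies to them. Altogether,
\begin{equation}\label{fdglobal}
|16\Delta_hX-\Delta_{2h}X|\lesssim(|h|/\eta)^6+\eta^{15/4}\lesssim|h|^{9/4}.
\end{equation}
The constant depends only on $R$ and on the norms of the fields $P_j$ and their transforms in disks of radius $R$. By approximability, \eqref{fdglobal} therefore holds for $X=\prod_jO_j(z_j)$, locally uniformly in all the points.

Restore the variable $z$, and let $h\to0$ along a ray of argument $\vartheta$. The correlations are continuous. By \eqref{transf}, $|h|^{-2}\Delta_hX$ converges as a distribution to $2\RE(e^{2i\vartheta}\mathcal B)$, where $\mathcal B$ is the left side of the BPZ equation. Hence $|h|^{-2}(16\Delta_hX-\Delta_{2h}X)$ converges to $24\RE(e^{2i\vartheta}\mathcal B)$. By \eqref{fdglobal} this vanishes for every $\vartheta$.
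\end{proof}

\subsection{Four-point functions and the constant $C_L$}

\begin{proof}[Proof of Theorem~\ref{T3}(ii) and (iii)]
For $x=e^{-u}$, define
\[
F(u)=|x|^{5/4}\lim_{w\to\infty}\frac{\la\phi(x)\phi(1)\psi(0)\psi(w)\ra}{\la\psi(0)\psi(w)\ra}.
\]
Define $\hat F$ in the same way with $\hp(1)$ in place of $\phi(1)$. By M\"obius covariance, the ratio in (iii) is $F/b^2$. Using covariance to eliminate the other derivatives in Theorem~\ref{T2}, we obtain
\begin{equation}\label{ode}
\mathcal DF=0,\qquad \mathcal D\hat F=-\frac{\lambda F}{8\sinh^2(u/2)},\qquad
\mathcal D=\frac23\partial_u^2+\frac12\coth\frac u2\;\partial_u-\frac5{32\sinh^2(u/2)} .
\end{equation}
The operator $\mathcal D$ is elliptic, so $F$ and $\hat F$ are real-analytic. Being real, they also satisfy the conjugate equations.

We need their limiting behavior. As $x\to0$, the odd field $\phi_a(x)\psi_a(0)$ has norm $O(|x|^{-5/4-5/48})$ in $B_{2|x|}$, for small $a$. By Proposition~\ref{odd}, it equals a multiple of $\psi_a(0)$ up to $O(|x|^{-5/4+c})$. Pairing with $\psi(w)$ identifies the multiple. Hence $F\to b^2$ as $x\to0$. As $u\to0$, apply \eqref{vac} to $\phi_a(x)\phi_a(1)$ and to $\phi_a(x)\hp_a(1)$. This gives
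\begin{equation}\label{asy}
|u|^{5/2}F\to0,\qquad |u|^{5/2}\hat F\to N .
\end{equation}

The holomorphic solutions of $\mathcal De=0$ are spanned by
\[
e_0=(1-x)^{-5/4}{}_2F_1(-\tfrac12,-\tfrac54;\tfrac14;x),\qquad
e_1=x^{3/4}(1-x)^{-5/4}{}_2F_1(\tfrac14,-\tfrac12;\tfrac74;x).
\]
So $F$ is a Hermitian form in $e_0,e_1$. The form is diagonal, because $F$ is single-valued around $x=0$. By Gauss's formula, $e_j\sim A_ju^{-5/4}$ as $u\to0$, where
\[
A_0=\frac{\Gamma(1/4)}{\Gamma(3/4)\Gamma(3/2)},\qquad A_1=\frac{\Gamma(7/4)}{\Gamma(3/2)\Gamma(9/4)},\qquad \frac{A_0}{A_1}=\tau .
\]
The two limits of $F$ now force $F=b^2(|e_0|^2-\tau^2|e_1|^2)$. This proves (iii).

The exponents of $\mathcal D$ at $u=0$ are $-5/4$ and $3/4$. So $e_0+\tau e_1\sim2A_0u^{-5/4}$ and $e_0-\tau e_1\sim A'u^{3/4}$ for some real $A'$. The Wronskian of $e_0$ and $e_1$ in $u$ is $-\frac34(2\sinh(u/2))^{-3/2}$, as one sees by letting $x\to0$. Comparing at $u=0$ gives $2A_0A'=\frac34\tau$. Since $F=b^2\RE\big[(e_0-\tau e_1)\overline{(e_0+\tau e_1)}\big]$, we get
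\begin{equation}\label{near1}
|u|^{5/2}F=q\,(u^2+\bar u^2)+O(|u|^3),\qquad q=\tfrac38\tau b^2 .
\end{equation}

By \eqref{ode}, $\hat F$ is annihilated by $\mathcal D\circ\sinh^2(u/2)\circ\mathcal D$ and by its conjugate. This operator has a regular singularity at $0$, with the same two exponents, and it is even in $u$. Frobenius expansion, single-valuedness and \eqref{asy} give
\[
|u|^{5/2}\hat F=N+u^2T(L)+\bar u^2\,\overline T(L)+O(|u|^3),\qquad L=\log|u|^2,
\]
for a polynomial $T$. The expansion may be differentiated termwise. With $\partial=u\partial_u$, we have
\[
|u|^{5/2}u^2\,\mathcal D\,|u|^{-5/2}=\tfrac23\partial(\partial-2)+u^2\big(\tfrac1{12}\partial-\tfrac5{96}\big)+O(u^4).
\]
Comparing the coefficients of $\bar u^2$ and $u^2$ in \eqref{ode} gives
\[
\tfrac23\big(\overline T''-2\overline T'\big)=-\tfrac12\lambda q,\qquad
\tfrac23\big(T''+2T'\big)-\tfrac5{96}N=-\tfrac12\lambda q .
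\]
The first equation forces $T'=\frac38\lambda q$. The second then gives $\lambda q=\frac5{96}N$. By \eqref{CL} and \eqref{near1},
\[
C_L=\frac{\lambda b^2}N=\frac5{96}\cdot\frac8{3\tau}=\frac{\Gamma(3/4)^2}{3\,\Gamma(1/4)^2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB60} L.~Ahlfors and L.~Bers, Riemann's mapping theorem for variable metrics, \emph{Ann. of Math.} 72 (1960).
\bibitem{ACJ26} M.~Ang, G.~Cai, J.~L.~Jacobsen, R.~Nivesvivat, P.~Roux, X.~Sun and B.~Wu, Exact solution of three-point functions in critical loop models, arXiv:2604.05503.
\bibitem{BPZ84} A.~Belavin, A.~Polyakov and A.~Zamolodchikov, Infinite conformal symmetry in two-dimensional quantum field theory, \emph{Nucl. Phys. B} 241 (1984).
\bibitem{Cai26} G.~Cai, Boundary four-point connectivities of conformal loop ensembles, arXiv:2603.28161.
\bibitem{Cam24} F.~Camia, Conformal covariance of connection probabilities and fields in 2D critical percolation, \emph{Comm. Pure Appl. Math.} 77 (2024).
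\bibitem{CF24} F.~Camia and Y.~Feng, Conformally covariant probabilities, operator product expansions, and logarithmic correlations in two-dimensional critical percolation, arXiv:2407.04246.
\bibitem{CF25} F.~Camia and Y.~Feng, The percolation energy field and its logarithmic partner, arXiv:2508.16047.
\bibitem{CN06} F.~Camia and C.~Newman, Two-dimensional critical percolation: the full scaling limit, \emph{Comm. Math. Phys.} 268 (2006).
\bibitem{CN07} F.~Camia and C.~Newman, Critical percolation exploration path and $\mathrm{SLE}_6$: a proof of convergence, \emph{Probab. Theory Related Fields} 139 (2007).
\bibitem{DF84} V.~Dotsenko and V.~Fateev, Conformal algebra and multipoint correlation functions in 2D statistical models, \emph{Nucl. Phys. B} 240 (1984).
\bibitem{DGLZ} H.~Du, Y.~Gao, X.~Li and Z.~Zhuang, Sharp asymptotics for arm probabilities in critical planar percolation, arXiv:2205.15901.
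\bibitem{Dub06} J.~Dub\'edat, Euler integrals for commuting SLEs, \emph{J. Stat. Phys.} 123 (2006).
\bibitem{GPS13} C.~Garban, G.~Pete and O.~Schramm, Pivotal, cluster, and interface measures for critical planar percolation, \emph{J. Amer. Math. Soc.} 26 (2013).
\bibitem{Gur93} V.~Gurarie, Logarithmic operators in conformal field theory, \emph{Nucl. Phys. B} 410 (1993).
\bibitem{GMQ21} E.~Gwynne, J.~Miller and W.~Qian, Conformal invariance of $\mathrm{CLE}_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$, \emph{Int. Math. Res. Not.} (2021).
\bibitem{He24} Y.~He, Logarithmic operators in $c=0$ bulk CFTs, arXiv:2411.18696.
\bibitem{JSW26} S.~Jin, X.~Sun and B.~Wu, Disk 2-point functions for conformal loop ensemble: a derivation from the SLE loop CFT, arXiv:2611.27767.
\bibitem{LSW02} G.~Lawler, O.~Schramm and W.~Werner, One-arm exponent for critical 2D percolation, \emph{Electron. J. Probab.} 7 (2002).
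\bibitem{LSW03} G.~Lawler, O.~Schramm and W.~Werner, Conformal restriction: the chordal case, \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem{MW26} J.~Miller and W.~Werner, On the direct SLE-martingale approach to the integrability of conformal loop ensembles, arXiv:2610.31648.
\bibitem{Nol08} P.~Nolin, Near-critical percolation in two dimensions, \emph{Electron. J. Probab.} 13 (2008).
\bibitem{Smi01} S.~Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, \emph{C. R. Acad. Sci. Paris} 333 (2001).
\bibitem{SW01} S.~Smirnov and W.~Werner, Critical exponents for two-dimensional percolation, \emph{Math. Res. Lett.} 8 (2001).
\bibitem{VJS12} R.~Vasseur, J.~L.~Jacobsen and H.~Saleur, Logarithmic observables in critical percolation, \emph{J. Stat. Mech.} (2012), L07001.
\bibitem{Zha20} D.~Zhan, Two-curve Green's function for 2-SLE: the interior case, \emph{Comm. Math. Phys.} 375 (2020).
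\end{thebibliography}

\end{document}
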